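\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{url}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title{Prime and almost prime denominators with small partial quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the denominators of continued fractions whose partial quotients are very small. Firstly, we prove unconditionally that infinitely many integers with at most $2$ prime factors are denominators of fractions whose partial quotients are all $1$ or $2$. Secondly, assuming the generalised Riemann hypothesis, we prove that infinitely many primes are denominators of fractions whose partial quotients are all at most $3$. Both results rest on a level of distribution for continuants which equals the Hausdorff dimension of the associated Cantor set, whatever the size of the spectral gap.
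\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Zaremba \cite{Zaremba} conjectured that every integer $d\geq 2$ is the denominator of a reduced fraction
\[
  \frac bd=[a_1,\dots,a_n]:=\cfrac{1}{a_1+\cfrac{1}{\ddots+\cfrac{1}{a_n}}}
\]
with all $a_i\leq 5$. With $5$ replaced by a large absolute constant, this was recently proved by Shkredov \cite{Shkredov} for prime $d$ and by Zhang \cite{Zhang} for all $d$. Much smaller bounds are expected to suffice once $d$ is large. Niederreiter \cite{Niederreiter} conjectured that $3$ is enough, and Hensley \cite{Hensley96} went further.

\begin{conjecture}[Hensley]\label{hensleycon}
Every sufficiently large integer is the denominator of a reduced fraction whose partial quotients all lie in $\{1,2\}$.
\end{conjecture}

To describe what is known, let $\cA$ be an \emph{alphabet}, by which we mean a finite set of at least two positive integers. Let $\cR_\cA$ be the set of reduced fractions $[a_1,\dots,a_n]$ with all $a_i\in\cA$. Let $\delta=\delta_\cA\in(0,1)$ be the Hausdorff dimension of the set of infinite continued fractions with partial quotients in $\cA$. One has
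\begin{equation}\label{dims}
  \delta_{\{1,2\}}=0.53128\ldots,\qquad \delta_{\{1,2,3\}}=0.70566\ldots,
\end{equation}
see \cite{Good,JP} and \cite{Jenkinson} respectively. Up to a constant factor, $\cR_\cA$ contains $N^{2\delta}$ fractions with $d\leq N$. Thus, for $\cA=\{1,2\}$, there are only just enough fractions for Conjecture \ref{hensleycon} to be plausible.

Using the circle method, Bourgain and Kontorovich \cite{BK14} showed that almost every integer is a denominator for $\cA=\{1,\dots,50\}$, and that infinitely many primes occur. Huang \cite{Huang} obtained the same conclusions for $\{1,\dots,5\}$. Kan \cite{KanIV,KanV} has proved density results when $\delta$ exceeds roughly $0.78$, which covers $\{1,2,3,4\}$. The two alphabets in \eqref{dims} lie well below this range, and it is an open problem whether either produces infinitely many prime denominators.

For such alphabets one can turn to the affine sieve of Bourgain, Gamburd and Sarnak \cite{BGS}. Combined with congruence counting for semigroups (see \cite{MOW}), it produces denominators with a bounded number of prime factors. However, the bound depends on a spectral gap, and we know of no explicit value for $\{1,2\}$. Bourgain and Kontorovich \cite{BK15,BK18} have obtained levels of distribution beyond those given by the known gaps in related problems, but only when $\delta$ is close to $1$.

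Our first result shows that two prime factors suffice. We write $\Omega(d)$ for the number of prime factors of $d$, counted with multiplicity.

\begin{theorem}\label{almostthm}
Suppose that $\delta_\cA>0.53$. Then $\cR_\cA$ contains $N^{2\delta-o(1)}$ fractions $b/d$ with $d\leq N$ and $\Omega(d)\leq 2$, and these have at least $N^{\delta-o(1)}$ distinct denominators.

In particular, infinitely many integers with at most two prime factors are denominators of fractions whose partial quotients all lie in $\{1,2\}$.
\end{theorem}

Our second result produces primes for Niederreiter's alphabet. It assumes the generalised Riemann hypothesis for Dirichlet $L$-functions (GRH). A proof of GRH has been announced by Alp\"oge \cite{Alpoge}, but we keep it as a hypothesis. It plays no part in Theorem \ref{almostthm}.

\begin{theorem}\label{primethm}
Assume GRH, and suppose that $\delta_\cA>2/3$. Then $\cR_\cA$ contains $N^{2\delta-o(1)}$ fractions $b/p$ with $p\leq N$ prime, and these have at least $N^{\delta-o(1)}$ distinct denominators.

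In particular, under GRH, infinitely many primes are denominators of fractions whose partial quotients are all at most $3$.
\end{theorem}

The fractions that we construct have last partial quotient at least $2$, so neither theorem depends on which of the two expansions of a rational number is used.

Both proofs use Proposition \ref{levelprop}, which gives the level of distribution $N^{\delta-\eps}$. This is the level that a square-root error term for every modulus would give. We write a denominator as a scalar product of two vectors, each taken from a large set. On average over $q$, the divisor bound shows that these sets are spread over $\mathbb{P}^1(\Z/q\Z)$ as evenly as possible, up to a factor $N^{o(1)}$. A very short word inserted between the two vectors then removes this loss, for which any positive spectral gap is enough. The bilinear structure, and the use of product sets of words, come from \cite{BK14}. Averaging over the modulus with the divisor bound was used for random walks on $\Z/q\Z$ by Eberhard and Varj\'u \cite{EV}.

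For $\cA=\{1,2\}$, the denominators are as large as the $1.88$th power of this level. This is slightly too large for Richert's logarithmic weights \cite{Richert}. We therefore use their refinement due to Buchstab and Laborde \cite{Laborde} (see also \cite{Iwaniec78}), with parameters chosen so that the numerical work can be checked by hand. For Theorem \ref{primethm} we instead bound a bilinear sum over the von Mangoldt function. There the Cauchy--Schwarz inequality leads to a congruence modulo a determinant, as in the work of Friedlander and Iwaniec \cite{FI98}.

Finally, we note what remains open. We do not prove the conjectures of Niederreiter or Hensley, and we do not find prime denominators for $\{1,2\}$. Because of the parity problem, information about divisibility alone cannot improve Theorem \ref{almostthm} to $\Omega(d)=1$. The weights of Greaves \cite[Chapter 5]{Greaves} should lower the constant $0.53$ a little, but we have not pursued this.

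\subsection{Outline of paper}
In Section \ref{contsect} we construct a large set of words and establish its level of distribution. Section \ref{sievesect} sets up the weighted sieve, and Theorem \ref{almostthm} is proved in Section \ref{almostsect}. Section \ref{bilsect} contains the bilinear estimate, from which we deduce Theorem \ref{primethm} in Section \ref{primesect}. Throughout, $p$ denotes a prime, $N$ is sufficiently large, and implied constants may depend on $\cA$ and on the small parameters $\eps$ and $\xi$.

\section{Preliminaries on continuants}\label{contsect}

\subsection{Words and continuants}
Fix an alphabet $\cA$ and put $A=\max\cA$. For a word $w=(a_1,\dots,a_n)$ in $\cA$, let
\[
  M(w)=\begin{pmatrix}0&1\\1&a_1\end{pmatrix}\cdots\begin{pmatrix}0&1\\1&a_n\end{pmatrix},
\]
with $M(w)=I$ for the empty word. We write $u(w)$ for the bottom row of $M(w)$, $v(w)$ for its right column, and $K(w)$ for its bottom right entry, the \emph{continuant} of $w$.

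Both $u(w)$ and $v(w)$ are primitive vectors $(x_1,x_2)$ with $0\leq x_1\leq x_2=K(w)$. The ratio $x_1/x_2$ equals $[a_n,\dots,a_1]$ for $u(w)$ and $[a_1,\dots,a_n]$ for $v(w)$. Hence either vector determines $w$ up to two possibilities, and determines it uniquely once the length is given. For a concatenation $ww'$ we have
\begin{equation}\label{concat}
  K(ww')=u(w)\cdot v(w'),\qquad K(w)K(w')\leq K(ww')\leq 2K(w)K(w').
\end{equation}
Appending a letter multiplies $K(w)$ by at most $A+1$, and a word with $K(w)\leq Y$ has length $O(\log 2Y)$.

\begin{lemma}[{Hensley \cite{Hensley89}, see also \cite[\S1.1]{BK14}}]\label{countlem}
For $Y\geq 1$, the number of words with $K(w)\leq Y$ is $\asymp Y^{2\delta}$.
\end{lemma}

We will need a crude bound that is valid for all moduli.

\begin{lemma}\label{crudelem}
For $2\leq q\leq Y$, the number of words with $K(w)\leq Y$ and $q\mid K(w)$ is $O(Y^{2\delta}q^{-\delta})$. In particular, each integer $d\geq 2$ is the continuant of $O(d^{\delta})$ words.
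\end{lemma}

\begin{proof}
Write $w=w_1w_2$, where $w_1$ is the longest prefix with $K(w_1)<\sqrt q$. Since $K(w)\geq q$, this prefix is proper, so $K(w_1)\geq\sqrt q/(A+1)$. By \eqref{concat} and Lemma \ref{countlem}, there are $O((Y/\sqrt q)^{2\delta})$ choices for $w_2$.

Now fix $w_2$, and suppose that $u$ and $u'$ are two possible values of $u(w_1)$. Then $q$ divides both $u\cdot v(w_2)$ and $u'\cdot v(w_2)$. As $v(w_2)$ is primitive, it follows that $q\mid\det(u,u')$. But $|\det(u,u')|<q$, so $u=u'$. This leaves at most two choices for $w_1$. For the last assertion, take $q=Y=d$.
\end{proof}

\subsection{A product set of words}
Let $k$ be the greatest common divisor of the differences of elements of $\cA$. Thus $k=1$ for the alphabets in \eqref{dims}. The matrices $M(a)$ with $a\in\cA$ are all congruent modulo $k$, so we may fix an even $\ell\geq 2$ such that
\begin{equation}\label{modk}
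  K(w)\equiv 1\pmod k\qquad\text{whenever $\ell$ divides the length of $w$.}
\end{equation}

\begin{lemma}\label{blocklem}
For large $Y$ there is a set $\cB(Y)$ of $\gg Y^{2\delta}/\log Y$ words, all of the same length, such that this length is divisible by $\ell$, and every $w\in\cB(Y)$ ends in $A$ and has $K(w)\leq Y$.
\end{lemma}

\begin{proof}
To each word with $K(w)\leq Y/(A+1)^{\ell}$, append between $1$ and $\ell$ copies of $A$ so that the length becomes divisible by $\ell$. This map is at most $\ell$-to-one. Now use Lemma \ref{countlem} and keep the most popular of the $O(\log Y)$ lengths.
\end{proof}

Fix $0<\eps\leq 10^{-3}$, and let $m$ be the largest multiple of $\ell$ with $(A+1)^m\leq N^{\eps}$. Writing $\cA^m$ for the set of all words of length $m$, we define the sets of concatenations
\begin{equation}\label{Edef}
  \cU=\cB(N^{1/3})\,\cB(N^{1/6}),\qquad \cV=\cB(N^{1/2-\eps}/8),\qquad \cE=\cU\,\cA^m\,\cV .
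\end{equation}
The factorisation of $\cU$ will only matter in Section \ref{primesect}. Each factor consists of words of a single length, so every word of $\cE$ factors uniquely, and distinct words of $\cE$ give distinct fractions in $\cR_\cA$. By \eqref{concat}, we have $2\leq K(w)\leq N$ for $w\in\cE$. Since $\delta<1$, Lemma \ref{blocklem} gives
\begin{equation}\label{sizes}
  |\cU|\geq N^{\delta-2\eps},\qquad |\cV|\geq N^{\delta-2\eps},\qquad |\cE|\geq N^{2\delta-2\eps}.
\end{equation}

For square-free $q$, we set
\[
  \cE_q=\{w\in\cE:q\mid K(w)\},\qquad r(q)=|\cE_q|-g(q)|\cE|.
\]
Here $g$ is the multiplicative function with $g(p)=1/(p+1)$ for $p\nmid k$, and $g(p)=0$ for $p\mid k$. By \eqref{modk}, $r(q)=0$ unless $(q,k)=1$.

\subsection{The level of distribution}
Our only spectral input is the following. When $k=1$ we apply it to $\SL_2(\Z)$ itself, for which it is a classical consequence of Selberg's eigenvalue bound.

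\begin{lemma}[{\cite[Theorem 1.2]{BGS}}]\label{expanderlem}
Let $S$ be a finite symmetric set generating a Zariski dense subgroup $\Gamma$ of $\SL_2(\Z)$. As $q$ runs over the square-free integers, the Cayley graphs of $\Gamma \bmod q$ with respect to $S$ form a family of expanders.
\end{lemma}

Let $\pi_q$ be the permutation representation of $\SL_2(\Z)$ on functions on $\mathbb{P}^1(\Z/q\Z)$, with the $\ell^2$ norm for counting measure. Put
\[
  T_q=|\cA|^{-2}\sum_{w\in\cA^2}\pi_q(M(w)).
\]

\begin{lemma}\label{gaplem}
There is $\rho=\rho(\cA)<1$ such that $\|T_qh\|\leq\rho\|h\|$ for all square-free $q$ coprime to $k$ and all $h$ of mean zero.
\end{lemma}

\begin{proof}
Let $\Gamma$ be generated by the symmetric set $S=\{M(w)^{-1}M(w'):w,w'\in\cA^2\}$. Write $U=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $L=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. For $a,a',b,b'\in\cA$,
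\[
  M(a,b)^{-1}M(a,b')=U^{b'-b},\qquad M(a,b)^{-1}M(a',b)=U^{-b}L^{a'-a}U^{b}.
\]
Hence $U^b\Gamma U^{-b}$ contains $U^k$ and $L^k$. So $\Gamma$ is Zariski dense, and it maps onto $\SL_2(\Z/q\Z)$ when $(q,k)=1$. In particular it fixes no nonzero function of mean zero on $\mathbb{P}^1(\Z/q\Z)$. By Lemma \ref{expanderlem}, $\sum_{\gamma\in S}\|\pi_q(\gamma)h-h\|^2\gg\|h\|^2$ for such functions, uniformly in $q$. The result now follows from the identity
\[
  \|h\|^2-\|T_qh\|^2=\frac{1}{2|\cA|^4}\sum_{w,w'\in\cA^2}\|\pi_q(M(w)^{-1}M(w'))h-h\|^2.\qedhere
\]
\end{proof}

We can now prove the key proposition.

\begin{proposition}\label{levelprop}
There is $\eta=\eta(\cA,\eps)>0$ such that
\[
  \sum_{q\leq N^{\delta-2\eps}}\mu^2(q)|r(q)|\ll|\cE|N^{-\eta}.
\]
\end{proposition}

\begin{proof}
Let $Q=N^{\delta-2\eps}$, and let $q\leq Q$ be square-free and coprime to $k$. For a primitive vector $x=(x_1,x_2)$, let $[x]$ be its class in $\mathbb{P}^1(\Z/q\Z)$, and let $x^\perp=(x_2,-x_1)$. Define
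\[
  f_q(P)=|\{w_1\in\cU:[u(w_1)^\perp]=P\}|,\qquad h_q(P)=|\{w_3\in\cV:[v(w_3)]=P\}|.
\]
We have $K(w_1w_2w_3)=u(w_1)\cdot M(w_2)v(w_3)$, and this is divisible by $q$ precisely when $[M(w_2)v(w_3)]=[u(w_1)^\perp]$. Therefore
\[
  |\cE_q|=|\cA|^m\,\langle T_q^{m/2}h_q,f_q\rangle .
\]
Since $|\mathbb{P}^1(\Z/q\Z)|=1/g(q)$, the constant parts of $f_q$ and $h_q$ contribute exactly $g(q)|\cE|$. Applying Lemma \ref{gaplem} to the remaining parts gives
\begin{equation}\label{rq}
  |r(q)|\leq|\cA|^m\rho^{m/2}\|f_q\|\,\|h_q\|.
\end{equation}

Now $\|f_q\|^2$ is the number of pairs $w_1,w_1'\in\cU$ with $q\mid\det(u(w_1),u(w_1'))$. If $w_1\neq w_1'$, this determinant is a nonzero integer of size at most $N^2$, so it has $N^{o(1)}$ divisors. Using $Q\leq|\cU|$ from \eqref{sizes}, we obtain
\[
  \sum_{q\leq Q}\|f_q\|^2\leq Q|\cU|+|\cU|^2N^{o(1)}\leq|\cU|^2N^{o(1)}.
\]
In the same way, $\sum_{q\leq Q}\|h_q\|^2\leq|\cV|^2N^{o(1)}$. Summing \eqref{rq} with the Cauchy--Schwarz inequality gives the bound $\rho^{m/2}N^{o(1)}|\cE|$. As $m\gg\log N$, the proposition follows.
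\end{proof}

\section{Sieve-theoretic preliminaries}\label{sievesect}

\subsection{The linear sieve}
For $\mathcal{C}\subset\cE$, let $S(\mathcal{C},z)$ be the number of $w\in\mathcal{C}$ such that $K(w)$ has no prime factor less than $z$. Let $P(z)=\prod_{p<z}p$. By Mertens' theorem, there is a constant $c_0=c_0(k)>0$ with
\begin{equation}\label{Vz}
  V(z):=\prod_{p<z}(1-g(p))=\frac{c_0}{\log z}\left(1+O\left(\frac1{\log z}\right)\right).
\end{equation}
So the linear sieve applies, in the following form.

\begin{lemma}[{\cite{Iwaniec80}, \cite[Chapter 11]{FI10}}]\label{linearsieve}
Let $\mathcal{C}\subset\cE$, $X>0$ and $2\leq z\leq L$. Put $s=\log L/\log z$ and
\[
  \mathfrak{R}=\sum_{q<L,\ q\mid P(z)}\bigl||\mathcal{C}\cap\cE_q|-g(q)X\bigr|.
\]
Then, uniformly as $L\to\infty$,
\begin{align*}
  S(\mathcal{C},z)&\leq XV(z)(F(s)+o(1))+\mathfrak{R},\\
  S(\mathcal{C},z)&\geq XV(z)(f(s)+o(1))-\mathfrak{R}\qquad(s\geq 2).
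\end{align*}
Here $F$ and $f$ are continuous, with $sF(s)=2e^\gamma$ for $1\leq s\leq3$, $f(2)=0$, $(sf(s))'=F(s-1)$ for $s>2$, and $(sF(s))'=f(s-1)$ for $s>3$.
\end{lemma}

Define
\[
  E(s)=0\quad(s\leq 3),\qquad E(s)=\int_2^{s-1}\frac{\log(x-1)}{x}\dd x\quad(3\leq s\leq5).
\]
Solving the equations for $F$ and $f$ gives
\begin{equation}\label{Ff}
  sF(s)=2e^\gamma(1+E(s))\quad(1\leq s\leq5),\qquad
  6f(6)=2e^\gamma\left(\log5+\int_3^5\frac{E(s)}{s}\dd s\right).
\end{equation}

\subsection{The Buchstab--Laborde weights}
Set
\[
  D=N^{0.53},\qquad\theta=\frac{50}{53},\qquad\text{so that } N=D^{2\theta}.
\]
For a prime $p$, write $t_p=\log p/\log D$. For $n>1$, let $t(n)$ be the least value of $t_p$ with $p\mid n$. With $x^+=\max(x,0)$, we define
\[
  W(n)=\theta-\sum_{p\mid n,\ t_p<\theta}c_p(n),\qquad
  c_p(n)=\begin{cases}\theta-t_p,&t_p=t(n),\\ \min(\theta-t_p,t(n)),&t_p>t(n).\end{cases}
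\]
Taking $c_p(n)=\theta-t_p$ in both cases would give Richert's weights.

\begin{lemma}\label{weightlem}
We have $W(n)<1$ for all $n>1$. If $n\leq N$ is square-free and $\Omega(n)\geq 3$, then $W(n)\leq0$.
\end{lemma}

\begin{proof}
The first claim holds since $c_p(n)\geq0$. For the second, let $x_1<x_2<x_3$ be the three smallest values of $t_p$ with $p\mid n$. Then $x_1+x_2+x_3\leq2\theta$, so $x_1<\theta$ and
\[
  W(n)\leq x_1-\min((\theta-x_2)^+,x_1)-\min((\theta-x_3)^+,x_1).
\]
If either minimum equals $x_1$, we are done. Otherwise $W(n)\leq x_1+x_2+x_3-2\theta\leq 0$.
\end{proof}

Let $\mathcal{W}$ be the sum of $W(K(w))$ over those $w\in\cE$ with $t(K(w))\geq1/6$. Considering the two cases in the definition of $c_p(n)$, one sees that
\[
  c_p(n)=(\theta-2t_p)^+\,\mathbf{1}_{t(n)\geq t_p}+\int_0^{\min(t_p,\theta-t_p)}\mathbf{1}_{t(n)\geq s}\dd s .
\]
Writing $s^*=\max(s,1/6)$, we therefore have
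\begin{multline}\label{Wsum}
  \mathcal{W}=\theta S(\cE,D^{1/6})\\
  -\sum_{1/6\leq t_p<\theta}\left((\theta-2t_p)^+S(\cE_p,p)+\int_0^{\min(t_p,\theta-t_p)}S(\cE_p,D^{s^*})\dd s\right).
\end{multline}

\subsection{The main term}
Applying the linear sieve to \eqref{Wsum} will lead to the constant
\begin{multline}\label{Mdef}
  \mathfrak{M}=\theta\left(\log5+\int_3^5\frac{E(s)}{s}\dd s\right)
  -\int_{1/6}^{\theta}\Biggl[(\theta-2t)^+\left(1+E\left(\frac{1-t}{t}\right)\right)\\
  +\int_0^{\min(t,\theta-t)}\left(1+E\left(\frac{1-t}{s^*}\right)\right)\dd s\Biggr]\frac{\mathrm{d}t}{t(1-t)} .
\end{multline}

\begin{proposition}\label{mainprop}
We have $\mathfrak{M}>0.0019$.
\end{proposition}

\begin{proof}
We begin with the terms that do not involve $E$. Since $(\theta-2t)^++\min(t,\theta-t)=\theta-t$, they contribute
\begin{equation}\label{noE}
  \theta\log5-\int_{1/6}^\theta\frac{\theta-t}{t(1-t)}\dd t
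  =\theta\log\frac1\theta+(1-\theta)\log\frac1{1-\theta}-\log\frac65>0.03519 .
\end{equation}

For the remaining terms, let $1/6\leq s\leq1/4$ and put
\[
  j(t)=\frac{E((1-t)/t)}{t(1-t)},\qquad J(s)=\int_s^{1/4}j(t)\dd t,\qquad I=\int_{1/6}^{1/4}t\,j(t)\dd t .
\]
Note that $j(t)=0$ for $t\geq1/4$. We claim that
\begin{equation}\label{symm}
  \int_s^{1-3s}E\left(\frac{1-t}{s}\right)\frac{\mathrm{d}t}{t(1-t)}=4J(s).
\end{equation}
Indeed, $2E(y)$ is the integral of $1/(x_1x_2)$ over the region $x_1,x_2\geq1$, $x_1+x_2\leq y-1$. Rescaling, and using $(x_1+x_2+x_3)/(x_1x_2x_3)=\sum_{i<i'}1/(x_ix_{i'})$, we get
\[
  \frac{1}{1-t}E\left(\frac{1-t}{s}\right)=\frac16\iint_{\substack{x_1,x_2,x_3\geq s\\x_1+x_2+x_3=1-t}}\frac{\mathrm{d}x_1\dd x_2}{x_1x_2x_3}.
\]
So the left side of \eqref{symm} is the integral of $1/(6tx_1x_2x_3)$ over the simplex on which the four variables are at least $s$ and have sum $1$. By the same formula, $J(s)$ is the integral over the part of this simplex where $t$ is the smallest variable. Thus \eqref{symm} follows by symmetry.

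The substitution $s=(1-t)/t$ gives $\int_3^5E(s)s^{-1}\dd s=J(1/6)$. Hence the first two occurrences of $E$ in \eqref{Mdef} together contribute
\[
  \theta J(1/6)-\int_{1/6}^{1/4}(\theta-2t)j(t)\dd t=2I .
\]
The third occurrence vanishes unless $t<1-3s^*$, and in that case the condition $s\leq\theta-t$ holds automatically. By \eqref{symm}, it therefore contributes
\[
  -4\int_0^{1/4}J(s^*)\dd s=-4I .
\]
So $\mathfrak{M}>0.03519-2I$.

It remains to bound $I$. Substituting $y=(1-t)/t$ and integrating by parts,
\begin{align*}
  I=\int_3^5\frac{E(y)}{y(y+1)}\dd y&=\int_3^5\frac{\log(y-2)}{y-1}\log\frac{5(y+1)}{6y}\dd y\\
  &\leq\frac16\int_3^5\frac{\log(y-2)}{y(y-1)}(5-y)\dd y .
\end{align*}
On $[3,5]$ we have $\log(y-2)\leq y-3$. Using the tangent line at $y=4$, we also have
\[
  \log(y-2)\leq0.5y-1.3068\leq0.06\,y(y-1),
\]
where the last step holds because $0.56^2<4\cdot0.06\cdot1.3068$. Consequently
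\[
  I\leq\frac16\int_3^5\min\left(\frac{y-3}{6},0.06\right)(5-y)\dd y=\frac{0.019008+0.080688}{6}=0.016616 ,
\]
and $\mathfrak{M}>0.03519-0.033232>0.0019$.
\end{proof}

\section{Proof of Theorem \ref{almostthm}}\label{almostsect}

Suppose that $\delta>0.53$, and take $\eps\leq10^{-3}$ so small that $\delta-2\eps>0.53$. Then Proposition \ref{levelprop} covers all moduli up to $D$. Put
\[
  C=\frac{2e^\gamma c_0|\cE|}{\log D}.
\]
Lemma \ref{linearsieve} with $L=D$, together with \eqref{Vz} and \eqref{Ff}, gives
\begin{equation}\label{lower}
  S(\cE,D^{1/6})\geq C\left(\log5+\int_3^5\frac{E(s)}s\dd s+o(1)\right).
\end{equation}

Next let $1/6\leq s\leq t_p<\theta$. We apply the upper bound of Lemma \ref{linearsieve} to $\cE_p$, with $X=g(p)|\cE|$ and $L=D/p\geq D^{3/53}$. If $D^s>D/p$, we first use $S(\cE_p,D^s)\leq S(\cE_p,D/p)$. In both cases the sifting primes are less than $p$, and we obtain
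\begin{equation}\label{upper}
  S(\cE_p,D^s)\leq\frac{Cg(p)}{1-t_p}\left(1+E\left(\frac{1-t_p}{s}\right)+o(1)\right)+\sum_{q<D/p}\mu^2(pq)|r(pq)|,
\end{equation}
uniformly in $p$ and $s$. By Proposition \ref{levelprop}, the sum over $p$ of the remainder terms in \eqref{upper} is $O(|\cE|N^{-\eta}\log N)=o(C)$.

We now insert \eqref{lower} and \eqref{upper} into \eqref{Wsum}. By Mertens' theorem, summation over $p$ against $g(p)$ may be replaced by integration against $\mathrm{d}t/t$, with an error $o(1)$. Hence, by Proposition \ref{mainprop},
\begin{equation}\label{Wlower}
  \mathcal{W}\geq(\mathfrak{M}+o(1))C\gg\frac{|\cE|}{\log N}\geq\frac{N^{2\delta-2\eps}}{\log N}.
\end{equation}

If $w$ appears in $\mathcal{W}$ and $K(w)$ is not square-free, then $p^2\mid K(w)$ for some $p\geq D^{1/6}$. By Lemma \ref{crudelem}, the number of such words is
\[
  \ll N^{2\delta}\sum_{p\geq D^{1/6}}p^{-2\delta}\ll N^{2\delta}D^{-(2\delta-1)/6}\leq N^{2\delta-0.005}.
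\]
This is negligible in comparison with \eqref{Wlower}, since $2\eps\leq0.002$. It now follows from Lemma \ref{weightlem} that $\gg N^{2\delta-2\eps}/\log N$ words $w\in\cE$ have $\Omega(K(w))\leq2$.

These words give distinct fractions in $\cR_\cA$ with denominator at most $N$. By Lemma \ref{crudelem}, each denominator occurs $O(N^\delta)$ times. Since $\eps$ is arbitrarily small, we have the lower bounds in Theorem \ref{almostthm}. The matching upper bound for the number of fractions is Lemma \ref{countlem}, and the final assertion follows from \eqref{dims}.\qed

\section{A bilinear estimate}\label{bilsect}

In this section we assume GRH. The letter $\xi$ denotes an arbitrarily small positive number, which may change from line to line. For $R\geq2$, let
\[
  \Lambda_R(n)=\sum_{q\mid n,\ q\leq R}\mu(q)\log\frac Rq,\qquad\Lambda^\flat=\Lambda-\Lambda_R .
\]

\subsection{Character sums}
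We use GRH only through the following standard bounds.

\begin{lemma}[{See \cite[\S5.7]{IK}}]\label{grhlem}
Let $\chi$ be a character modulo $c$, and let $\operatorname{Re}s\geq1/2+\xi$. Then $1/L(s,\chi)\ll(c(1+|\operatorname{Im}s|))^\xi$. The same bound holds for $L(s,\chi)$ and $L'(s,\chi)/L(s,\chi)$ if $|s-1|\geq1/4$.
\end{lemma}

Fix a smooth function $\Theta$, compactly supported in $(0,\infty)$ and equal to $1$ on $[1/16,5]$. For $X\geq1$, $h\geq 1$ and real $t$, set
\[
  \alpha_t(n)=\Lambda^\flat(n)\,\Theta(n/X)\,(n/X)^{it},\qquad S_h(\chi,t)=\sum_{n\geq1}\alpha_t(hn)\chi(n).
\]

\begin{lemma}\label{charlem}
Let $X\leq R^2$ and $hc\leq R^2$. For every character $\chi$ modulo $c$,
\[
  S_h(\chi,t)\ll\frac{R^\xi}{h^{1/2}}\left(X^{1/2}(1+|t|)^\xi+\mathbf{1}_{\chi=\chi_0}\frac{X}{R^{1/2}(1+|t|)^{2}}\right).
\]
\end{lemma}

\begin{proof}
Write a square-free $q$ as $q_1q_2$, with $q_1\mid h$ and $(q_2,h)=1$. Then $q\mid hn$ if and only if $q_2\mid n$. Hence $\sum_n\Lambda_R(hn)\chi(n)n^{-s}=L(s,\chi)P(s)$, where
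\begin{align*}
  P(s)&=\sum_{q_1\mid h}\mu(q_1)\sum_{\substack{q_2\leq R/q_1\\(q_2,h)=1}}\frac{\mu(q_2)\chi(q_2)}{q_2^s}\log\frac{R}{q_1q_2}\\
  &=\sum_{q_1\mid h}\frac{\mu(q_1)}{2\pi i}\int_{(2)}\frac{(R/q_1)^z}{L(s+z,\chi')}\frac{\mathrm{d}z}{z^2}.
\end{align*}
Here $\chi'$ is the character modulo $hc$ induced by $\chi$. Moving the contour to $\operatorname{Re}z=\xi$ and using Lemma \ref{grhlem}, we get $P(s)\ll(R|s|)^\xi$ on the line $\operatorname{Re}s=1/2+\xi$. When $\chi=\chi_0$ and $s=1$, we move instead to $\operatorname{Re}z=-1/2+\xi$. This crosses a simple pole at $z=0$, and gives
\begin{equation}\label{P1}
  P(1)=\mathbf{1}_{h=1}\frac{c}{\varphi(c)}+O\bigl(R^\xi(h/R)^{1/2}\bigr).
\end{equation}

If $h>1$, then $\Lambda(hn)\Theta(hn/X)$ is nonzero for only $O(1)$ values of $n$, and for none unless $h\ll X$. So the contribution of $\Lambda$ to $S_h(\chi,t)$ is acceptable in this case. What remains, for any $h$, is
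\[
  \frac1{2\pi i}\int_{(2)}\widetilde\Theta(s+it)\left(\frac Xh\right)^s\left(-\mathbf{1}_{h=1}\frac{L'}{L}(s,\chi)-L(s,\chi)P(s)\right)\mathrm{d}s,
\]
where the Mellin transform $\widetilde\Theta$ decays rapidly on vertical lines. We move the contour to $\operatorname{Re}s=1/2+\xi$, where Lemma \ref{grhlem} gives the first term of the stated bound. There is a pole only if $\chi=\chi_0$. By \eqref{P1}, the bracketed function then has residue $O(R^\xi(h/R)^{1/2})$ at $s=1$, which gives the second term.
\end{proof}

\subsection{The sum over scalar products}

\begin{proposition}\label{bilprop}
Let $1\leq Y,Z\leq R$. Let $\cY$ and $\cZ$ be sets of primitive integer vectors $(x_1,x_2)$ with $0\leq x_1\leq x_2$. Suppose that $Y/2<x_2\leq Y$ on $\cY$, and that $Z/2<x_2\leq Z$ on $\cZ$. Then
\[
  \Biggl|\sum_{u\in\cY}\sum_{v\in\cZ}\Lambda^\flat(u\cdot v)\Biggr|^2\ll R^\xi\,|\cY|\,|\cZ|\,(Z^2+Y^2Z).
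\]
\end{proposition}

\begin{proof}
Put $X=YZ$. Fix smooth functions $\Phi,\Psi\geq0$, where $\Phi$ is supported in $[1/4,2]$ and equals $1$ on $[1/2,1]$, and $\Psi$ is supported in $[-1/2,3/2]$ and equals $1$ on $[0,1]$. Let $\omega(v)=\Phi(v_2/Z)\Psi(v_1/v_2)$. On the support of $\omega$ we have $X/16\leq u\cdot v\leq5X$ for all $u\in\cY$.

By the Cauchy--Schwarz inequality, the left side of the proposition is at most $|\cZ|\sum_{u,u'\in\cY}G(u,u')$, where
\[
  G(u,u')=\sum_{v\in\Z^2}\omega(v)\Lambda^\flat(u\cdot v)\Lambda^\flat(u'\cdot v).
\]
The divisor bound gives $G(u,u)\ll R^\xi Z^2$. After a second application of Cauchy--Schwarz, it therefore suffices to prove that
\begin{equation}\label{goal}
  \sum_{u\neq u'}|G(u,u')|^2\ll R^\xi\,Y^2X^2 .
\end{equation}

\medskip\noindent\textbf{Step 1: a change of variables.}
For $u\neq u'$, put $\Delta=\det(u,u')$ and $T=Y^2/|\Delta|$. Then $0<|\Delta|\leq Y^2$, so $T\geq 1$. Choose an integer vector $u^*$ with $\det(u,u^*)=1$. Then $u'=\kappa u+\Delta u^*$ for some integer $\kappa$, and $(\kappa,\Delta)=1$ because $u'$ is primitive. It follows that $v\mapsto(u\cdot v,u'\cdot v)$ is a bijection from $\Z^2$ onto the lattice
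\[
  \mathcal{L}(\Delta,\kappa)=\{(n,n')\in\Z^2:n'\equiv\kappa n\ (\mathrm{mod}\ \Delta)\}.
\]

We claim that each $\Delta$ and each class $\kappa$ modulo $\Delta$ arise from $O(T)$ pairs $(u,u')$. Indeed, for any such pair, $(u_1,u_1')$ and $(u_2,u_2')$ form a basis of $\mathcal{L}(\Delta,\kappa)$ consisting of vectors of length $O(Y)$. A lattice of index $|\Delta|$ with such a basis has $O(T)$ points of length $O(Y)$, so there are $O(T)$ choices for $(u_2,u_2')$. The value of $\Delta$ then determines $(u_1,u_1')$ up to a multiple of $(u_2,u_2')$. Since $u_2>Y/2$, this leaves $O(1)$ possibilities.

\medskip\noindent\textbf{Step 2: separating the variables.}
Regard $\omega(v)$ as a smooth function of $(n,n')=(u\cdot v,u'\cdot v)$. By Mellin inversion,
\begin{gather*}
  G(u,u')=\iint_{\mathbb{R}^2}\widehat\omega(t,t')\,B(\kappa;t,t')\dd t\dd t',\\
  B(\kappa;t,t')=\sum_{(n,n')\in\mathcal{L}(\Delta,\kappa)}\alpha_t(n)\alpha_{t'}(n'),
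\end{gather*}
where
\[
  \widehat\omega(t,t')=\frac1{4\pi^2}\iint\omega(v)\left(\frac nX\right)^{-it}\left(\frac{n'}X\right)^{-it'}\frac{\mathrm{d}n\dd n'}{nn'}.
\]
Substitute $v=(Zsy,Zs)$, and write $\lambda_1(y)=(u_1y+u_2)/Y$ and $\lambda_2(y)=(u_1'y+u_2')/Y$. This gives
\[
  \widehat\omega(t,t')=\frac1{4\pi^2T}\int\frac{\Phi(s)}{s^{1+i(t+t')}}\dd s\int\frac{\Psi(y)}{\lambda_1^{1+i(t+t')}\lambda_2}\left(\frac{\lambda_2}{\lambda_1}\right)^{-it'}\mathrm{d}y .
\]
The first integral is $O((1+|t+t'|)^{-4})$. In the second, $\lambda_1$ and $\lambda_2$ lie in $[1/4,5/2]$ and have bounded slopes, while the derivative of $\log(\lambda_2/\lambda_1)$ is $\pm1/(T\lambda_1\lambda_2)$. Estimating trivially if $|t'|\leq T$, and integrating by parts twice otherwise, we bound it by $O((1+|t+t'|)^2(1+|t'|/T)^{-2})$. Hence
\begin{equation}\label{Hdef}
  \widehat\omega(t,t')\ll H(t,t'):=\frac{1}{T\,(1+|t+t'|)^{2}\,(1+|t'|/T)^{2}} .
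\end{equation}
Thus $G(u,u')\ll G^*(\kappa):=\iint H(t,t')|B(\kappa;t,t')|\dd t\dd t'$, and the right side depends only on $\Delta$ and $\kappa$.

\medskip\noindent\textbf{Step 3: the mean square over $\kappa$.}
Fix $\Delta$, and let $\|\cdot\|$ be the $\ell^2$ norm over reduced classes $\kappa$ modulo $\Delta$. On $\mathcal{L}(\Delta,\kappa)$ we have $(n,\Delta)=(n',\Delta)$. Calling this common value $h$ and using characters, we find that
\[
  B(\kappa;t,t')=\sum_{hc=|\Delta|}\frac1{\varphi(c)}\sum_{\chi\bmod c}\chi(\kappa)S_h(\chi,t)S_h(\overline\chi,t').
\]
Each reduced class modulo $c$ lifts to at most $h$ reduced classes modulo $hc$. So, by orthogonality and then Lemma \ref{charlem},
\begin{align*}
  \|B(\cdot\,;t,t')\|&\leq\sum_{hc=|\Delta|}\Biggl(\frac h{\varphi(c)}\sum_{\chi\bmod c}|S_h(\chi,t)S_h(\overline\chi,t')|^2\Biggr)^{1/2}\\
  &\ll R^\xi X(1+|t|)^\xi(1+|t'|)^\xi+\frac{R^\xi X^2}{R|\Delta|^{1/2}}\left(\frac1{(1+|t|)^4}+\frac1{(1+|t'|)^4}\right).
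\end{align*}
The last term comes from the principal characters, for which we used $h\varphi(c)\gg|\Delta|R^{-\xi}$. By \eqref{Hdef}, the integral of $H$ against $(1+|t|)^\xi(1+|t'|)^\xi$ is $O(T^{2\xi})$. Its integral against either $(1+|t|)^{-4}$ or $(1+|t'|)^{-4}$ is $O(1/T)$. Minkowski's inequality now gives
\[
  \|G^*\|\ll R^\xi\left(X+\frac{X^2}{RT|\Delta|^{1/2}}\right)\ll R^\xi X,
\]
since $T|\Delta|^{1/2}\geq Y$ and $X\leq RY$. Combining this with the count in Step 1,
\[
  \sum_{u\neq u'}|G(u,u')|^2\ll R^\xi\sum_{0<|\Delta|\leq Y^2}\frac{Y^2}{|\Delta|}X^2,
\]
which proves \eqref{goal}.
\end{proof}

\section{Proof of Theorem \ref{primethm}}\label{primesect}

Assume GRH and suppose that $\delta>2/3$. Take $\eps\leq10^{-3}$ so small that $\delta-2\eps>2/3$, and set $R=N^{2/3}$. We evaluate $\sum_{w\in\cE}\Lambda(K(w))$ by writing $\Lambda=\Lambda_R+\Lambda^\flat$.

Since $R\leq N^{\delta-2\eps}$, Proposition \ref{levelprop} gives
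\[
  \sum_{w\in\cE}\Lambda_R(K(w))=|\cE|\sum_{q\leq R}\mu(q)g(q)\log\frac Rq+O(|\cE|N^{-\eta}\log N).
\]
We have $\sum_q\mu(q)g(q)q^{-s}=\mathfrak{S}(s)/\zeta(1+s)$, where
\[
  \mathfrak{S}(s)=\prod_p\frac{1-g(p)p^{-s}}{1-p^{-1-s}}
\]
converges absolutely and is bounded for $\operatorname{Re}s\geq-1/4$, and $\mathfrak{S}(0)>0$. Applying Perron's formula and moving the contour to $\operatorname{Re}s=-1/4$, we obtain
\begin{equation}\label{sharp}
  \sum_{w\in\cE}\Lambda_R(K(w))=(\mathfrak{S}(0)+o(1))|\cE| .
\end{equation}

For $\Lambda^\flat$ we split the words of $\cE$ at a different place. By \eqref{Edef}, each is uniquely of the form $w_1w_2$, with
\[
  w_1\in\cB(N^{1/3}),\qquad w_2\in\cB(N^{1/6})\,\cA^m\,\cV .
\]
Here $K(w_1w_2)=u(w_1)\cdot v(w_2)$ and $K(w_2)\leq N^{2/3}/2$, by \eqref{concat}. The vectors $u(w_1)$ are distinct, and so are the vectors $v(w_2)$. We divide both families into dyadic ranges and apply Proposition \ref{bilprop} with $Y\leq2N^{1/3}$ and $Z\leq N^{2/3}$. In each of the $O(\log^2N)$ cases we have $Z^2+Y^2Z\ll N^{4/3}$. Hence, by \eqref{sizes},
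\begin{equation}\label{flat}
  \sum_{w\in\cE}\Lambda^\flat(K(w))\ll N^{2/3+\eps}|\cE|^{1/2}\leq N^{2/3+2\eps-\delta}|\cE|=o(|\cE|).
\end{equation}

Adding \eqref{sharp} and \eqref{flat} gives $\sum_{w\in\cE}\Lambda(K(w))\sim\mathfrak{S}(0)|\cE|$. By Lemma \ref{crudelem}, proper prime powers contribute $O(N^{1/2+\delta}\log N)=o(|\cE|)$ to this sum. So $K(w)$ is prime for $\gg N^{2\delta-2\eps}/\log N$ words $w\in\cE$. The theorem now follows from Lemmas \ref{countlem} and \ref{crudelem} and from \eqref{dims}, exactly as at the end of Section \ref{almostsect}.\qed

\end{document}
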